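\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}

\numberwithin{equation}{subsection}
\newtheorem{theo}[equation]{{\sc Theorem}}
\newtheorem{cor}[equation]{{\sc Corollary}}
\newtheorem{lem}[equation]{{\sc Lemma}}
\newtheorem{prop}[equation]{{\sc Proposition}}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[Boundary regularity and the Steklov spectrum]{Corners and boundary regularity from the Steklov spectrum of a planar domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

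\begin{document}

\begin{abstract}
We show that the Steklov spectrum of a simply connected planar Lipschitz domain determines whether the boundary is real-analytic, whether it is smooth, and, for each $r\ge 3/2$, whether it is of Sobolev class $H^r$. In particular, a simply connected domain with a corner is never Steklov isospectral to a smooth simply connected one. The proof compares the Dirichlet-to-Neumann operator with a Fourier multiplier in arclength and applies trace inequalities to finite-dimensional models of it.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Steklov problem}
Let $\Omega\subset\C$ be a bounded domain with Lipschitz boundary. Its Steklov eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\dots$ are the numbers $\sigma$ for which the problem
\[
\Delta u=0\ \text{ in }\Omega,\qquad \partial_\nu u=\sigma u\ \text{ on }\partial\Omega
\]
has a nonzero solution. They form the spectrum of the Dirichlet-to-Neumann operator $\Lambda$; see \cite{GP,CGGS} for surveys. Let $s$ be arclength on $\partial\Omega$, oriented so that $\Omega$ lies to the left, and put $D=-i\,d/ds$ and $M=|D|$. We denote the eigenvalues of $M$ by $\mu_0\le\mu_1\le\dots$. A boundary component of length $L$ contributes to this list a zero and two copies of $2\pi n/L$ for each $n\ge1$.

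Regularity of the boundary forces the two spectra to be close. For smooth domains,
\begin{equation}\label{smoothas}
\sigma_k-\mu_k=O(k^{-\infty}).
\end{equation}
This is due to Rozenblum and Guillemin--Melrose in the simply connected case (see \cite{Ed1}) and to \cite{GPPS} in general. Polterovich, Sher and Toth \cite{PST} showed that $\Lambda-M$ has a real-analytic kernel when the boundary is real-analytic, and deduced that in this case
\begin{equation}\label{analyticas}
\sigma_k-\mu_k=O(e^{-ck})\quad\text{for some }c>0.
\end{equation}

This paper is about the opposite direction. The Steklov spectrum does not determine a planar domain, even an analytic and strictly convex one \cite{HST}, but it might still determine how regular the boundary is. The basic instance of this problem was raised by Dryden, Gordon, Moreno, Rowlett and Villegas-Blas \cite{DGMRV}: does the Steklov spectrum detect corners, that is, does it distinguish convex polygons from smooth simply connected domains? They showed that it does for triangles and convex quadrilaterals, and found restrictions on the side lengths of other polygons. Their approach, like that of \cite{KLPPS}, rests on the eigenvalue asymptotics for polygons obtained in \cite{LPPS}. Some corners are invisible to these asymptotics. For example, by \cite{LPPS}, a curvilinear polygon whose angles all equal $\pi/5$ satisfies $\sigma_k-\mu_k\to0$.

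\subsection{Main results}
Our methods apply beyond the Lipschitz class. A Jordan domain $\Omega$ with rectifiable boundary is a \emph{Smirnov domain} if, for a conformal map $f$ of the unit disk $\DD$ onto $\Omega$, the function $\log|f'|$ is the Poisson integral of its boundary values. Simply connected Lipschitz domains, and more generally chord-arc domains, have this property \cite[Ch.~7]{Po2}. For any rectifiable Jordan domain we set
\begin{equation}\label{minmax}
\sigma_k=\inf_{\dim V=k+1}\ \sup_{0\ne u\in V}\frac{\int_\Omega|\nabla u|^2}{\int_{\partial\Omega}|u|^2\,ds},
\end{equation}
where $V$ consists of harmonic functions that are continuous on $\overline\Omega$ and have finite Dirichlet integral. For Lipschitz domains these are the usual eigenvalues.

Normalize the perimeter to be $2\pi$, so that $\mu_k=\lceil k/2\rceil$ is the Steklov spectrum of $\DD$. With $\log_+=\max(\log,0)$, define
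\begin{equation}\label{theta}
\Theta_\Omega(\lambda)=\sum_{k\ge1}\log_+\frac{\lambda}{\sigma_k}-\sum_{k\ge1}\log_+\frac{\lambda}{\mu_k}
=\int_0^\lambda\frac{N_\Omega(t)-N_\DD(t)}{t}\,dt,
\end{equation}
where $N_\Omega$ and $N_\DD$ are the eigenvalue counting functions. The value $+\infty$ is allowed.

For $r\ge3/2$, we say that $\partial\Omega$ is \emph{of class $H^r$} if it is a chord-arc curve and its arclength parametrization belongs to the Sobolev space $H^r$. The chord-arc condition is automatic when $r>3/2$. The curves of class $H^{3/2}$ are the Weil--Petersson curves \cite{Bi}. They have no corners, because a function in $H^{1/2}$ cannot have a jump.

\begin{theo}\label{main}
Let $\Omega$ be a Smirnov domain of perimeter $2\pi$. Then $\Theta_\Omega\ge0$, and the following statements hold.
\begin{enumerate}
\item For every $r\ge3/2$, the boundary $\partial\Omega$ is of class $H^r$ if and only if
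\[
\int_1^\infty\lambda^{2r-4}\,\Theta_\Omega(\lambda)\,d\lambda<\infty.
\]
\item The boundary is $C^\infty$ if and only if $\Theta_\Omega(\lambda)=O(\lambda^{-\infty})$.
\item The boundary is real-analytic if and only if $\Theta_\Omega(\lambda)=O(e^{-c\lambda})$ for some $c>0$.
\end{enumerate}
\end{theo}

This is a Steklov counterpart of the theorems of Marchenko--Ostrovskii \cite{MO} and Trubowitz \cite{Tr}, which read off the regularity of a periodic potential from the spectrum of Hill's operator.

Given some initial regularity, the topological assumption can be dropped, and \eqref{smoothas} and \eqref{analyticas} have exact converses.

\begin{theo}\label{multi}
Let $\Omega$ be a bounded planar domain with $C^4$ boundary and any number of boundary components. Then $\partial\Omega$ is $C^\infty$ if and only if \eqref{smoothas} holds, and it is real-analytic if and only if \eqref{analyticas} holds.
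\end{theo}

These theorems answer the question about corners.

\begin{cor}\label{corners}
\begin{enumerate}
\item Suppose that two bounded simply connected planar Lipschitz domains are Steklov isospectral. If one boundary is of class $H^r$ with $r\ge3/2$, or $C^\infty$, or real-analytic, then so is the other. In particular, if one of them has a corner, the other is not smooth.
\item No convex polygon is Steklov isospectral to a smoothly bounded planar domain, whether simply connected or not.
\item Among all bounded planar domains with $C^4$ boundary, smoothness and real-analyticity of the boundary are Steklov spectral invariants.
\end{enumerate}
\end{cor}

\begin{rem}
The Smirnov condition cannot be omitted from Theorem \ref{main}. Keldysh and Lavrentiev constructed a rectifiable Jordan domain which is not a Smirnov domain and for which $|f'|=1$ almost everywhere on $\partial\DD$ (see \cite[Ch.~10]{Du}). For this domain, \eqref{minmax} gives $\sigma_k=\mu_k$ for all $k$. Simple connectivity is also used in an essential way, and we do not know whether Corollary \ref{corners}(1) holds without it.
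\end{rem}

\begin{rem}
For domains already known to be smooth, Edward \cite{Ed1,Ed2} and Jollivet--Sharafutdinov \cite{JS2} bounded Sobolev norms of the conformal factor by values of the Steklov zeta function, and obtained compactness of isospectral sets; see \cite{JW} for multiply connected domains. The positivity of the diagonal entries of $\Lambda-M$, and its use together with convexity, appear in \cite{JS1}. These results do not apply to a rough domain, since the trace identities behind them require regularity and smoothing the domain changes its spectrum. The use of conjugate harmonic functions to compare Steklov eigenvalues with those of the disk goes back to Hersch, Payne and Schiffer \cite{HPS}. For smooth domains, the relation $\Theta_\Omega(\infty)=0$ is the determinant formula of Edward and Wu \cite{EW}.
\end{rem}

\subsection{Sketch of the proof}
As in \cite{PST}, we use the exponentials $e^{ins}$ as approximate eigenfunctions. Let $A$ be the matrix of $M^{-1/2}\Lambda M^{-1/2}$ in this basis, and put $p=2r-3$. We show that both conditions in Theorem \ref{main}(1) are equivalent to
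\begin{equation}\label{HS}
\sum_{m,n\ne0}|m|^p\,|A_{mn}-\delta_{mn}|^2<\infty.
\end{equation}

Section 2 relates \eqref{HS} to the geometry. In one direction we take the key step of \cite[\S2.3]{PST}, which is to subtract the logarithmic kernel of the circle from that of the curve, and carry it out at the sharp Sobolev regularity. In the other direction we glue the exterior of a disk to $\Omega$ by arclength. The errors of the approximate eigenfunctions then control the Grunsky coefficients of a univalent function, from which the regularity of the curve can be recovered.

Section 3 relates \eqref{HS} to the spectrum. Formally, harmonic conjugation shows that $A=e^X$, where $X$ exchanges positive and negative frequencies. For finite matrices of this form, $\tr(\Lambda^p-M^p)$ is a moment of $\Theta$, and trace inequalities show that it is comparable to the sum in \eqref{HS}. The main point is to make this rigorous with no regularity at hand. We truncate $A$ at frequency $N$ and correct the truncation to a matrix that is exactly of the form $e^X$. Both the size of the correction and the contribution of the eigenvalues above $N$ are bounded by a single value of $\Theta_\Omega$ near $N$. Both errors therefore vanish along a suitable sequence of truncations.

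The main results are assembled in Section 4. Two lemmas on matrices are proved in the Appendix.

\subsection{Example: domains modelled on an ellipse}
The following classical separation of variables shows the structure of the argument. Let $g(w)=w+c/w$ with $c>0$ small, and let $E$ be the interior of the ellipse $g(\partial\DD)$. Choose a holomorphic function $\psi$ on $E$ with $\Re\psi(g(w))=\log|g'(w)|$ for $|w|=1$. A primitive $\Psi$ of $e^{-\psi}$ is univalent, and $s\mapsto\Psi(g(e^{is}))$ is an arclength parametrization of the analytic boundary of $\Omega=\Psi(E)$.

The Chebyshev polynomials give holomorphic functions on $\Omega$ with boundary values $e^{ins}+c^ne^{-ins}$. Hence $\cos ns$ and $\sin ns$ are eigenfunctions of $\Lambda$ with eigenvalues $ne^{\mp x_n}$, where $x_n=\log\frac{1+c^n}{1-c^n}$. The matrix $X$ couples only the frequencies $n$ and $-n$, and
\[
\Theta_\Omega(\lambda)=\sum_{n\ge1}\max\big(x_n-|\log(\lambda/n)|,\,0\big).
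\]
Thus $\Theta_\Omega$ is nonnegative and decays exponentially. For $p>0$,
\[
p^2\int_0^\infty\lambda^{p-1}\Theta_\Omega(\lambda)\,d\lambda=2\sum_{n\ge1}n^p(\cosh px_n-1),
\]
which is comparable to $\sum n^px_n^2$.

\section{Dirichlet form in arclength coordinates}

\subsection{Conformal transplantation}
In Sections 2 and 3, $\Omega$ is a Smirnov domain of perimeter $2\pi$, and $\gamma:\T=\R/2\pi\Z\to\partial\Omega$ is its arclength parametrization. Functions on $\partial\Omega$ are regarded as functions of $s\in\T$. Define a homeomorphism $h$ of $\T$ by $f(e^{i\theta})=\gamma(h(\theta))$. By the theorem of F. and M. Riesz, $h$ and $h^{-1}$ are absolutely continuous.

Let $\cH$ be the space of functions $u$, modulo constants, with $u\circ h\in H^{1/2}$. It is a Hilbert space with inner product
\[
\cE(u,v)=\sum_{j\in\Z}|j|\,\widehat{u\circ h}(j)\,\overline{\widehat{v\circ h}(j)}.
\]
By conformal invariance, $2\pi\cE(u,u)$ is the Dirichlet integral of the harmonic extension of $u$ to $\Omega$. Let $\cJ$ be the unitary involution of $\cH$ that multiplies $\widehat{u\circ h}(j)$ by $\sgn j$. It acts as $1$ on boundary values of holomorphic functions and as $-1$ on their complex conjugates.

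Write $\langle u,v\rangle=\frac1{2\pi}\int u\bar v\,ds$. The integral $\int\bar v\,du$ does not depend on the parametrization. So for $u\in C^1(\T)$ and continuous $v$,
\begin{equation}\label{pairing}
\langle Du,v\rangle=\sum_j j\,\widehat{u\circ h}(j)\,\overline{\widehat{v\circ h}(j)},
\end{equation}
with the series summed in the sense of Ces\`aro. If moreover $u,v\in\cH$, the right-hand side equals $\cE(\cJ u,v)$.

All matrices below are indexed by $\Z\setminus\{0\}$, and $e_n$ are the standard basis vectors. We write $M=\operatorname{diag}(|n|)$ and $J=\operatorname{diag}(\sgn n)$. For a matrix $B$, we denote by $B_N$ its block with indices $1\le|m|,|n|\le N$; the subscript is omitted for $M$ and $J$. Put $\epsilon_n=|n|^{-1/2}e^{ins}$.

\begin{lem}\label{gram}
Suppose that $\sigma_1>0$. Then $\epsilon_n\in\cH$ for all $n$, and the matrix $A_{mn}=\cE(\epsilon_n,\epsilon_m)$ has the following properties for every $N$:
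\begin{enumerate}
\item $A_N\ge J$ and $A_N\ge -J$;
\item the $k$th largest eigenvalue of $M^{-1/2}A_NM^{-1/2}$ is at most $1/\sigma_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L^2_0$ be the space of functions in $L^2(\T)$ with mean zero. Since $\sigma_1>0$, subtraction of the mean is a bounded operator $\iota:\cH\to L^2_0$. By \eqref{minmax}, the numbers $1/\sigma_k$, $k\ge1$, are the max-min values of $\iota^*\iota$, and hence also of $\iota\iota^*$.

Let $u$ be a trigonometric polynomial in $s$. Apply \eqref{pairing} to all $v$ for which $v\circ h$ is a trigonometric polynomial. These $v$ are dense in $\cH$, so $u\in\cH$ and $\iota^*Du=\cJ u$. Since $e^{ins}=\sgn(n)|n|^{-1/2}D\epsilon_n$, the matrix of $\iota\iota^*$ in the basis $e^{ins}$ is
\begin{equation}\label{inverse}
JM^{-1/2}AM^{-1/2}J.
\end{equation}
The max-min principle now gives (2). Property (1) is the inequality $|\langle Du,u\rangle|=|\cE(\cJ u,u)|\le\cE(u,u)$.
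\end{proof}

From now on we write $Z=A-I$. Condition \eqref{HS} says that $M^{p/2}Z$ is Hilbert--Schmidt.

\subsection{The quasisymmetric case}\label{qs}
We use two known facts. First, composition with $h$ maps $H^{1/2}$ into itself if and only if $h$ is quasisymmetric, and it is then an isomorphism \cite{NS}. Second, $h$ is quasisymmetric if $\partial\Omega$ is a chord-arc curve \cite[Ch.~7]{Po2}. The first fact and the density of trigonometric polynomials show that $h$ is also quasisymmetric whenever $\sigma_1>0$ and $A$ is bounded.

Suppose that $h$ is quasisymmetric. Then $\cH=H^{1/2}/\C$ with equivalent norms. Hence $\sigma_1>0$, the $\epsilon_n$ form a Riesz basis of $\cH$, and $A$ is bounded and invertible. By \eqref{inverse}, the numbers $1/\sigma_k$ are the eigenvalues of the compact operator $M^{-1/2}AM^{-1/2}$.

We identify operators on $\cH$ with their matrices in the basis $\epsilon_n$. Then \eqref{pairing} reads $A\cJ=J$. As $\cJ^2=I$, we obtain
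\begin{equation}\label{sympl}
AJA=J,\qquad \cJ-J=JZ.
\end{equation}

\subsection{Layer potentials on curves of finite regularity}

\begin{prop}\label{geomtomat}
Let $\partial\Omega$ be of class $H^r$ with $r\ge3/2$, and let $p=2r-3$. Then \eqref{HS} holds, and moreover
\begin{equation}\label{offdiag}
\sum_{m,n}\frac{|m|}{|n|}\,|Z_{mn}|^2<\infty.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} Following \cite{PST}, consider the quotient
\[
Q(s,t)=\frac{\gamma(s)-\gamma(t)}{e^{is}-e^{it}}.
\]
The function $(e^{ijs}-e^{ijt})/(e^{is}-e^{it})$ is a sum of $|j|$ terms $\pm e^{i(ms+nt)}$ with $m+n=j-1$ and $|m|,|n|\le|j|$. Therefore $Q\in H^{r-1/2}(\T^2)$. By the chord-arc condition, $|Q|$ is bounded above and bounded away from zero.

We claim that $Q$ has a logarithm in $H^{r-1/2}(\T^2)$. The complement of the diagonal in $\T^2$ is a cylinder, on which $Q$ is a continuous map to $\C\setminus\{0\}$. This map is homotopic to a constant: first deform $h$ to the identity, and then replace $f(w)$ by $(f(\rho w)-f(0))/\rho$ and let $\rho$ decrease to $0$. So $Q$ has a continuous logarithm on the cylinder, with gradient $\nabla Q/Q\in L^2$. The difference $\log Q(s,t)-\log Q(t,s)$ is constant and antisymmetric, hence zero. The traces of $\log Q$ from the two sides of the diagonal therefore agree, and $\log Q\in H^1(\T^2)$. If $r>3/2$, then $Q$ and $\log Q$ are continuous on $\T^2$, and the claim follows because $H^{r-1/2}(\T^2)$ is stable under composition with smooth functions.

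Write $\log Q=\sum q_{mn}e^{i(ms-nt)}$ and define
\[
\cK u(s)=\frac1{2\pi i}\int_\T\partial_t\log Q(s,t)\,u(t)\,dt.
\]
This operator annihilates constants. Its matrix entries on $\cH$ have moduli $|mn|^{1/2}|q_{mn}|$. Since $r-\frac12=1+\frac p2$, it follows that
\begin{equation}\label{KHS}
M^{p/2}\cK\quad\text{and}\quad M^{1/2}\cK M^{-1/2}\quad\text{are Hilbert--Schmidt.}
\end{equation}
The same is true of the operator $\cK'u=\overline{\cK\bar u}$.

\emph{Step 2.} Let $u$ be the boundary value of a polynomial in $z$. By Cauchy's theorem,
\[
\int_\T\big(u(t)-u(s)\big)\frac{\gamma'(t)\,dt}{\gamma(t)-\gamma(s)}=0.
\]
Substitute
\[
\frac{\gamma'(t)}{\gamma(t)-\gamma(s)}=\frac{ie^{it}}{e^{it}-e^{is}}+\partial_t\log Q(s,t).
\]
The first term contributes $-2\pi iP_-u$, where $P_-$ is the projection onto negative frequencies. Hence $P_-u=\cK u$, which means that $(\cJ-J)u=2\cK u$ in $\cH$.

Polynomials are dense in the holomorphic Dirichlet space of a Jordan domain, so this identity holds whenever $\cJ u=u$. By complex conjugation, $(\cJ-J)u=-2\cK'u$ whenever $\cJ u=-u$. Thus $Y=\cJ-J=JZ$ satisfies
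\[
Y=\cK(I+\cJ)-\cK'(I-\cJ)=K_1+K_2Y,
\]
where $K_1=\cK(I+J)-\cK'(I-J)$ and $K_2=\cK+\cK'$ both have property \eqref{KHS}. Since $Y$ is bounded, $M^{p/2}Y$ is Hilbert--Schmidt. This is \eqref{HS}.

Finally, write $K_2=K_3+K_4$, where $K_4$ has finitely many nonzero entries and both $K_3$ and $M^{1/2}K_3M^{-1/2}$ have norm less than $1$. Then
\[
Y=\sum_{j\ge0}K_3^j\,(K_1+K_4Y).
\]
The matrix $M^{1/2}K_4YM^{-1/2}$ is bounded and has finite rank. Hence $M^{1/2}YM^{-1/2}$ is Hilbert--Schmidt, which is \eqref{offdiag}.
\end{proof}

\subsection{Conformal welding by arclength}
We now prove the converse. It is here that the Smirnov condition is used.

\begin{prop}\label{mattogeom}
Suppose that $\sigma_1>0$ and that \eqref{HS} holds for some $p\ge0$. Then $\partial\Omega$ is of class $H^{(p+3)/2}$.
\end{prop}

\begin{proof}
Put $a=(p+1)/2$.

\emph{Step 1.} The matrix $A$ is bounded, so $h$ is quasisymmetric. By the conformal welding theorem \cite[Ch.~III]{Le}, there are a bounded quasidisk $\widetilde\Omega$, a conformal map $\Phi:\Omega\to\widetilde\Omega$, and a conformal map $g(w)=w+O(1)$ of $\{|w|>1\}$ onto the exterior of $\widetilde\Omega$, such that
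\begin{equation}\label{weld}
\Phi(\gamma(s))=g(e^{is}).
\end{equation}
The Grunsky coefficients $c_{mn}=c_{nm}$ of $g$ are defined by
\begin{equation}\label{grunsky}
\log\frac{g(w)-g(\zeta)}{w-\zeta}=-\sum_{m,n\ge1}c_{mn}w^{-m}\zeta^{-n}.
\end{equation}
Recall from \cite[Ch.~3]{Po1} that the matrix $(\sqrt{mn}\,c_{mn})$ has norm at most $1$, and that the Faber polynomials $F_n$ of $g$ satisfy $F_n(g(w))=w^n+n\sum_mc_{mn}w^{-m}$.

For $n\ge1$ set $G\epsilon_n=\sum_m\sqrt{mn}\,c_{mn}\epsilon_{-m}$. By \eqref{weld}, $\epsilon_n+G\epsilon_n$ is the boundary value of the holomorphic function $n^{-1/2}F_n\circ\Phi$, so it is fixed by $\cJ$. By \eqref{sympl}, this gives $2G=JZ(I+G)$ on positive frequencies. Hence $M^{p/2}G$ is Hilbert--Schmidt. By the symmetry of $c_{mn}$,
\begin{equation}\label{bk}
\sum_{k\ge2}k^pb_k^2<\infty,\qquad\text{where}\quad b_k^2=\sum_{m+n=k}mn|c_{mn}|^2.
\end{equation}

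\emph{Step 2.} We claim that $\log g'\in H^a(\T)$ and that $\partial\widetilde\Omega$ is a chord-arc curve. For $p=0$ this is known. The Grunsky matrix of a quasicircle is Hilbert--Schmidt if and only if $\log g'$ has finite Dirichlet integral (see \cite[Ch.~2]{TT} and \cite{Sh}), and such curves are chord-arc \cite{Bi}.

Let $p>0$, and put
\[
u_k=\sum_{m+n=k}c_{mn},\qquad v_k=\sum_{m+n=k}mn\,c_{mn}.
\]
The Cauchy--Schwarz inequality gives $|u_k|^2\le Cb_k^2k^{-1}\log k$ and $|v_k|\le k^{3/2}b_k$. Fix $0<\delta<\min(1,p/4)$. By \eqref{bk}, the sequence $(k^{a-\delta}u_k)$ is in $\ell^2$. Since $a-2\delta>1/2$, the sequence $(k^\delta u_k)$ is in $\ell^1$.

To remove the loss of $\delta$, we use the Schwarzian derivative. Setting $\zeta=w$ in \eqref{grunsky} gives $U:=\log g'=-\sum u_kw^{-k}$. Applying $6\partial_w\partial_\zeta$ before setting $\zeta=w$ gives $U''-\frac12(U')^2=-6\sum v_kw^{-k-2}$. Comparing coefficients, we find
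\[
k(k+1)u_k=6v_k-\tfrac12\sum_{j+l=k}jl\,u_ju_l.
\]
Consequently
\[
k^a|u_k|\le6k^{p/2}b_k+C\sum_{j\le k/2}j^\delta|u_j|\,(k-j)^{a-\delta}|u_{k-j}|.
\]
The right-hand side is in $\ell^2$ by \eqref{bk} and Young's inequality. So $\log g'\in H^a$. As $a>1/2$, the Jordan curve $\partial\widetilde\Omega$ is of class $C^1$, and the claim is proved.

\emph{Step 3.} Let $\psi=\log\Phi'$, so that $\psi\circ f=\log(\Phi\circ f)'-\log f'$. Differentiating \eqref{weld}, we see that almost everywhere
\begin{equation}\label{tangent}
\gamma'(s)=ie^{is}g'(e^{is})\,e^{-\psi(\gamma(s))}.
\end{equation}
Thus $\Re\psi$ has boundary values $\log|g'|\in H^a\subset H^{1/2}$. Both $\Omega$ and $\widetilde\Omega$ are Smirnov domains, so $\Re\psi\circ f$ is the Poisson integral of its boundary values. Therefore $\psi$ has finite Dirichlet integral, and its boundary value is, up to a constant,
\[
(I+\cJ)\log|g'|=(I+J+JZ)\log|g'|.
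\]
By \eqref{HS}, $Z$ maps $H^{1/2}$ to $H^a$, so this function lies in $H^a$.

Now \eqref{tangent} shows that $\gamma'(s)=ie^{is}e^{i\beta(s)}$ with a real function $\beta\in H^a$. Hence $\gamma'\in H^a$. In particular, $\gamma'$ is a unimodular function of vanishing mean oscillation, so its averages over short intervals have modulus close to $1$. Since $\gamma$ is injective, it is a chord-arc curve.
\end{proof}

\section{Finite-dimensional approximation of the spectrum}

\subsection{Truncated matrices}
Call a Hermitian matrix $B$, indexed by $1\le|m|,|n|\le N$, \emph{admissible} if $B\ge J$ and $B\ge-J$. Let $\rho_1\ge\dots\ge\rho_{2N}$ be the eigenvalues of $M^{-1/2}BM^{-1/2}$, and put
\[
\Theta[B](\lambda)=\sum_{k=1}^{2N}\Big(\log_+(\lambda\rho_k)-\log_+\frac{\lambda}{\mu_k}\Big).
\]
This function is monotone in $B$. If $\sigma_1>0$, then by Lemma \ref{gram} the matrix $A_N$ is admissible and
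\begin{equation}\label{compare}
\Theta[A_N](\lambda)\le\Theta_\Omega(\lambda),\qquad 0<\lambda\le N+1.
\end{equation}

\begin{lem}\label{normal}
Let $B$ be admissible.
\begin{enumerate}
\item There is a Hermitian matrix $X$ such that $XJ=-JX$ and $e^X\le B\le(\det B)\,e^X$.
\item With $K=\min(N,\lfloor\lambda\rfloor)$, we have $\Theta[B](\lambda)\ge\log\det B_K\ge0$. Here $\det B_0=1$.
\end{enumerate}
\end{lem}

\begin{lem}\label{traces}
Let $X$ be a Hermitian $2N\times2N$ matrix with $XJ=-JX$, and let $\tau_k$ be the eigenvalues of $M^{1/2}e^XM^{1/2}$. Then $e^X$ is admissible, and
\begin{equation}\label{dual}
\Theta[e^X](\lambda)=\sum_{k=1}^{2N}\Big(\log_+\frac{\tau_k}{\lambda}-\log_+\frac{\mu_k}{\lambda}\Big).
\end{equation}
For $p\ge0$,
\begin{equation}\label{lower}
\sum_n|n|^p\|Xe_n\|^2\le2\max(1,p)\int_0^\infty\lambda^{p-1}\Theta[e^X](\lambda)\,d\lambda.
\end{equation}
For $p>0$,
\begin{equation}\label{upper}
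\int_0^\infty\lambda^{p-1}\Theta[e^X](\lambda)\,d\lambda\le C\sum_n|n|^p\|Xe_n\|^2,
\end{equation}
where $C$ depends only on $p$ and on an upper bound for $\|X\|$.
\end{lem}

Both lemmas are proved in the Appendix. Lemma \ref{normal}(2) and \eqref{compare} give
\begin{equation}\label{positive}
\Theta_\Omega(\lambda)\ge\log\det A_{\lfloor\lambda\rfloor}\ge0
\end{equation}
when $\sigma_1>0$. If $\sigma_1=0$, then $\Theta_\Omega\equiv+\infty$. So $\Theta_\Omega\ge0$ in all cases.

\subsection{From the spectrum to the matrix}

\begin{prop}\label{spectomat}
Let $p\ge0$ and suppose that $\int_1^\infty\lambda^{p-1}\Theta_\Omega\,d\lambda<\infty$. Then $\sigma_1>0$ and \eqref{HS} holds.
\end{prop}

\begin{proof}
The function $\Theta_\Omega$ is finite at arbitrarily large points, so $\sigma_1>0$ and $\sigma_k\to\infty$. Hence $\Theta_\Omega$ is continuous and vanishes near $0$, and
\[
I_p:=\int_0^\infty\lambda^{p-1}\Theta_\Omega(\lambda)\,d\lambda<\infty.
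\]
Choose $\lambda_j\to\infty$ so that the numbers $d_j=\Theta_\Omega(\lambda_j)$ satisfy $\lambda_j^pd_j\to0$, and let $N_j=\lfloor\lambda_j\rfloor$. By Lemma \ref{normal}(1) and \eqref{positive}, there are Hermitian matrices $X^{(j)}$, anticommuting with $J$, such that $B^{(j)}=\exp X^{(j)}$ satisfies
\begin{equation}\label{sandwich}
B^{(j)}\le A_{N_j}\le e^{d_j}B^{(j)}.
\end{equation}

On $(0,\lambda_j]$ we have $\Theta[B^{(j)}]\le\Theta_\Omega$, by \eqref{compare} and monotonicity. For $\lambda\ge\lambda_j$, formula \eqref{dual} reduces to
\[
\Theta[B^{(j)}](\lambda)=\sum_k\log_+(\tau_k/\lambda).
\]
This is a nonincreasing function, and its value at $\lambda_j$ is at most $d_j$. In particular, $\tau_k\le\lambda_je^{d_j}$ for every $k$, so the function vanishes beyond $\lambda_je^{d_j}$. It follows that
\[
\int_0^\infty\lambda^{p-1}\Theta[B^{(j)}](\lambda)\,d\lambda\le I_p+d_j^2\lambda_j^pe^{pd_j}=I_p+o(1).
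\]

By \eqref{lower}, the sums $\sum_n|n|^p\|X^{(j)}e_n\|^2$ are bounded, and hence so are the norms $\|X^{(j)}\|$. For Hermitian $X$ we have $\|(e^X-I)v\|\le e^{\|X\|}\|Xv\|$. Therefore
\[
\sup_j\sum_{1\le|m|,|n|\le N_j}|m|^p\,|B^{(j)}_{mn}-\delta_{mn}|^2<\infty.
\]
By \eqref{sandwich}, $\|A_{N_j}-B^{(j)}\|\to0$. Fatou's lemma now gives \eqref{HS}.
\end{proof}

\subsection{From the matrix to the spectrum}

\begin{prop}\label{mattospec}
Suppose that $\sigma_1>0$, that \eqref{HS} holds for some $p\ge0$, and that \eqref{offdiag} holds. Then $\int_1^\infty\lambda^{p-1}\Theta_\Omega\,d\lambda<\infty$.
\end{prop}

\begin{proof}
We are in the situation of \S\ref{qs}. Suppose that admissible $2N\times2N$ matrices $B^{(N)}$, extended by zero, converge strongly to $A$. Since $M^{-1/2}$ is compact, $M^{-1/2}B^{(N)}M^{-1/2}$ converges in norm to $M^{-1/2}AM^{-1/2}$. Hence $\Theta[B^{(N)}]\to\Theta_\Omega$ pointwise. These functions are nonnegative, so Fatou's lemma applies to them.

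\emph{Case $p>0$.} By \eqref{sympl}, $X=\log A$ anticommutes with $J$. Moreover, $\|X_N\|\le\|X\|$ and $\|X_Ne_n\|\le\|Xe_n\|\le C\|Ze_n\|$. Take $B^{(N)}=\exp X_N$, apply \eqref{upper}, and let $N\to\infty$.

\emph{Case $p=0$.} By \eqref{sympl}, $A$ and $A^{-1}$ have the same diagonal. Since $A+A^{-1}-2I=ZA^{-1}Z$, we get $Z_{nn}\ge0$ and $\sum Z_{nn}<\infty$.

Let $t\ge1$, $K=\lfloor t\rfloor$ and $N>K$. The identity
\[
\log(1+t\rho)=\int_0^\infty\log_+(\lambda\rho)\,\frac{t\,d\lambda}{(t+\lambda)^2}
\]
shows that
\[
\int_0^\infty\Theta[A_N](\lambda)\,\frac{t\,d\lambda}{(t+\lambda)^2}=\log\frac{\det(M+tA_N)}{\det(M+tI)}.
\]
The inequalities of Fischer and Hadamard, together with $(A_K)^{-1}\le(A^{-1})_K$, give
\begin{align*}
\det(M+tA_N)&\le\det(M+tA_K)\prod_{K<|n|\le N}(|n|+tA_{nn}),\\
\det(M+tA_K)&=\det A_K\,\det\big(tI+M^{1/2}(A_K)^{-1}M^{1/2}\big)\\
&\le\det A_K\prod_{1\le|n|\le K}(t+|n|A_{nn}).
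\end{align*}
Let $W$ be the block of $A$ with rows $|n|\le K$ and columns $|m|>K$. By \eqref{sympl}, $A_KJA_K=J-WJW^*$, and so $(\det A_K)^2\le\exp\|W\|_{HS}^2$. Letting $N\to\infty$, we obtain
\[
\int_0^\infty\frac{t\,\Theta_\Omega(\lambda)\,d\lambda}{(t+\lambda)^2}
\le\frac12\sum_{|n|\le t<|m|}|Z_{mn}|^2+\sum_n\min\Big(\frac t{|n|},\frac{|n|}t\Big)Z_{nn}.
\]
Integration over $t\ge1$ against $dt/t$ yields
\[
\int_0^\infty\frac{\Theta_\Omega(\lambda)}{1+\lambda}\,d\lambda\le\frac12\sum_{|n|<|m|}|Z_{mn}|^2\log\frac{|m|}{|n|}+2\sum_nZ_{nn}.
\]
The right-hand side is finite by \eqref{offdiag}.
\end{proof}

\section{Proofs of the main results}

\subsection{Sobolev regularity}
We have already seen that $\Theta_\Omega\ge0$. Let $p=2r-3$. If $\partial\Omega$ is of class $H^r$, then the integral in Theorem \ref{main}(1) is finite by Propositions \ref{geomtomat} and \ref{mattospec}. The converse follows from Propositions \ref{spectomat} and \ref{mattogeom}. This proves Theorem \ref{main}(1).

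\subsection{Domains of arbitrary connectivity}
We next prove Theorem \ref{multi}. The ``only if'' statements are the results of \cite{GPPS} and \cite[\S3.1]{PST} quoted in the introduction. In this subsection, $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\partial\Omega,ds)$.

\begin{lem}\label{traceclass}
If $\partial\Omega$ is of class $C^4$, then $R=\Lambda-M$ is of trace class, and the series $\sum_k(\sigma_k-\mu_k)$ converges absolutely to $\tr R$.
\end{lem}

\begin{proof}
Let $\Pi$ be the projection onto locally constant functions, and put $M_1=M+\Pi$. Let $S$ be the operator on $\partial\Omega$ with kernel $-\frac1\pi\log|x-y|$. Green's formula gives $S\Lambda=I+T$, where $T$ is a multiple of the double layer operator and has a $C^2$ kernel. On each boundary component, the quotient $Q$ of Proposition \ref{geomtomat}, rescaled to the length of that component, is of class $C^3$ and does not vanish. So, as in \cite[\S2.3]{PST}, we have $S=M_1^{-1}+S_1$, where $S_1$ has a $C^3$ kernel. Hence
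\[
R=\Pi+M_1^{-1}\big(M_1^2T-(M_1^2S_1M_1)(M_1^{-1}\Lambda)\big).
\]
The operators $M_1^{-1}$, $M_1^2T$ and $M_1^2S_1M_1$ are Hilbert--Schmidt. The operator $M_1^{-1}\Lambda$ is bounded, by duality, because $\Lambda:H^1\to L^2$ is bounded. Thus $R$ is of trace class.

The eigenvalues of $M+tR$ are Lipschitz functions of $t$. For almost every $t$, their derivatives are the diagonal entries of $R$ in an orthonormal eigenbasis. Integrating over $0\le t\le1$ and summing proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{multi}]
Let $\varphi_k$ be an orthonormal basis of exponentials, each supported on one boundary component, with $D\varphi_k=\pm\mu_k\varphi_k$. For harmonic $u$, Stokes' theorem gives
\[
\langle(\Lambda+D)u,u\rangle=4\int_\Omega|\partial u|^2,\qquad
\langle(\Lambda-D)u,u\rangle=4\int_\Omega|\bar\partial u|^2.
\]
Therefore $R_k:=\langle R\varphi_k,\varphi_k\rangle\ge0$. Ky Fan's variational principle gives $\sum_{j<k}\sigma_j\le\sum_{j<k}(\mu_j+R_j)$. Subtracting this from the trace identity of Lemma \ref{traceclass}, we get
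\[
R_k\le\sum_{j\ge k}R_j\le\sum_{j\ge k}(\sigma_j-\mu_j).
\]
The coordinate function $z$ satisfies $(\Lambda+D)z=2Dz$. If $D\varphi_k=-\mu_k\varphi_k$, the Cauchy--Schwarz inequality for the nonnegative operator $\Lambda+D$ yields
\begin{equation}\label{fourier}
|\langle Dz,\varphi_k\rangle|^2\le\operatorname{Area}(\Omega)\sum_{j\ge k}(\sigma_j-\mu_j).
\end{equation}

Fix a boundary component of length $L$, and regard its unit tangent $v=dz/ds$ as a function of $w=e^{2\pi is/L}$. Write $v=v_++v_-$, where $v_-$ collects the negative frequencies. The function $v_+$ extends holomorphically to $\DD$ and continuously to $\overline\DD$. The Fourier coefficients of $v_-$ are bounded by \eqref{fourier}. Since $\bar v=1/v$, the positive coefficients of $v$ are given by
\begin{equation}\label{reflect}
\overline{\hat v(n)}=\frac1{2\pi i}\oint_{|w|=1}\frac{w^{n-1}}{v(w)}\,dw.
\end{equation}

If \eqref{analyticas} holds, then $v_-$ is holomorphic near the unit circle. Thus $v$ extends holomorphically and without zeros to a thin annulus inside the circle. Moving the contour in \eqref{reflect} shows that $\hat v(n)$ decays exponentially as $n\to+\infty$ as well. So $v$ is real-analytic.

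If \eqref{smoothas} holds, then $v_-$ is smooth. Extend it smoothly to $\overline\DD$ so that $\bar\partial v_-$ vanishes to infinite order on the circle. On a thin inner annulus, $v$ has no zeros and
\[
\bar\partial(1/v)=-v^{-2}\,\bar\partial v_-=O\big((1-|w|)^\infty\big).
\]
Stokes' theorem applied to \eqref{reflect} gives $\hat v(n)=O(n^{-\infty})$. So $v$ is smooth.
\end{proof}

\subsection{Smooth and real-analytic boundaries}
We now prove parts (2) and (3) of Theorem \ref{main}. Suppose that $\partial\Omega$ is smooth. By part (1), $\liminf_{\lambda\to\infty}\Theta_\Omega(\lambda)=0$. Hence \eqref{theta} gives
\[
\Theta_\Omega(\lambda)\le\int_\lambda^\infty\frac{|N_\Omega(t)-N_\DD(t)|}{t}\,dt
\le\sum_{\max(\sigma_k,\mu_k)\ge\lambda}\Big|\log\frac{\sigma_k}{\mu_k}\Big|.
\]
This is $O(\lambda^{-\infty})$ by \eqref{smoothas}. In the real-analytic case it decays exponentially, by \eqref{analyticas}.

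Conversely, if $\Theta_\Omega(\lambda)=O(\lambda^{-\infty})$, then $\partial\Omega$ is smooth by part (1). Between $\sigma_k$ and $\mu_k$, the function $N_\Omega-N_\DD$ has constant sign and modulus at least $1$. Therefore
\[
|\log(\sigma_k/\mu_k)|\le|\Theta_\Omega(\sigma_k)-\Theta_\Omega(\mu_k)|.
\]
So exponential decay of $\Theta_\Omega$ implies \eqref{analyticas}, and Theorem \ref{multi} shows that $\partial\Omega$ is real-analytic. \qed

\subsection{Isospectral domains}
It remains to prove Corollary \ref{corners}.

\begin{proof}[Proof of (1)]
Weyl's law $N_\Omega(\lambda)\sim\lambda\operatorname{Length}(\partial\Omega)/\pi$ holds for planar Lipschitz domains \cite{KLP}. So the two domains have the same perimeter, and Theorem \ref{main} applies after a common rescaling.
\end{proof}

\begin{proof}[Proof of (2)]
Consider a convex polygon with side lengths $\ell_1,\dots,\ell_n$. Let $\alpha_j\in(0,\pi)$ be the angle between sides $j$ and $j+1$, with indices taken modulo $n$, and put $c_j=\cos(\pi^2/2\alpha_j)$. By \cite{LPPS} (see also \cite{KLPPS}), its Steklov eigenvalues differ by $o(1)$ from the nonnegative zeros of
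\[
F(t)=\frac12\sum_{\xi\in\{\pm1\}^n}\Big(\prod_{\xi_j\ne\xi_{j+1}}c_j\Big)\cos\Big(t\sum_j\xi_j\ell_j\Big)-\prod_j\sin\frac{\pi^2}{2\alpha_j}.
\]
Positive zeros are counted with their multiplicity, and a zero at the origin with half of it.

We first show that $F''(0)<0$. The sum over $\xi$ is the trace of
\[
\prod_j\begin{pmatrix}e^{i\ell_jt}&0\\0&e^{-i\ell_jt}\end{pmatrix}\begin{pmatrix}1&c_j\\c_j&1\end{pmatrix}.
\]
Computed in the basis $(1,\pm1)$, this trace equals
\[
\sum_{\eta\in\{\pm1\}^n}\ \prod_j(1+\eta_jc_j)\prod_{\eta_{j-1}=\eta_j}\cos\ell_jt\prod_{\eta_{j-1}\ne\eta_j}i\sin\ell_jt.
\]
Only those $\eta$ with at most two cyclic sign changes contribute to the coefficient of $t^2$. Each of them contributes a negative multiple of $\prod_j(1+\eta_jc_j)\ge0$.

If $c_j=-1$ then $\alpha_j\le\pi/2$, and if $c_j=1$ then $\alpha_j\le\pi/4$. The exterior angles sum to $2\pi$, so at least one of the two values $\pm1$ is taken by $c_j$ at most once. Hence some $\eta$ with at most two sign changes satisfies $\eta_j=c_j$ whenever $|c_j|=1$. Its contribution is strictly negative, and so $F''(0)<0$.

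Now suppose that the polygon is isospectral to a smooth domain with $b$ boundary components, of lengths $L_1,\dots,L_b$. By simultaneous Diophantine approximation, there are $t_m\to\infty$ such that all the numbers $t_m\ell_j$ and $t_mL_j$ tend to $0$ modulo $2\pi$. By \eqref{smoothas}, there are $2b$ Steklov eigenvalues within $o(1)$ of $t_m$, and therefore $2b$ zeros of $F$. Since $F(t_m+\cdot)\to F$ locally uniformly on $\C$, Hurwitz's theorem shows that $F$ vanishes to order at least $2b$ at the origin. Thus $b=1$. The smooth domain is then simply connected, which contradicts (1).
\end{proof}

\begin{proof}[Proof of (3)]
Let $\mu_k$ and $\mu_k'$ be the sequences attached to two isospectral $C^4$ domains. By Lemma \ref{traceclass}, $\mu_k-\mu_k'\to0$. As in \cite{GPPS}, this forces the boundary lengths to agree. Indeed, away from its jumps, the counting function of $(\mu_k)$ equals
\[
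\sum_j\Big(\frac{L_j\lambda}{\pi}+\frac2\pi\sum_{m\ge1}\frac{\sin mL_j\lambda}{m}\Big).
\]
The two counting functions coincide outside a set of density zero. So their linear parts are equal, and their bounded parts have the same mean value against $\sin\omega\lambda$ for every $\omega>0$. The least $\omega$ for which this mean is nonzero is $\min_jL_j$. Removing one corresponding summand and repeating, we recover all the lengths. Hence $\mu_k=\mu_k'$ for all $k$, and Theorem \ref{multi} applies.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{normal} and \ref{traces}}

\subsection{Correcting an admissible matrix}
The construction below is a form of Williamson's normal form for positive matrices.

\begin{proof}[Proof of Lemma \ref{normal}]
Clearly $B\ge0$. If $\langle Bv,v\rangle=0$, then $(B+J)v=(B-J)v=0$, so $v=0$. Thus $B$ is positive definite.

The Hermitian matrix $T=B^{-1/2}JB^{-1/2}$ satisfies $\|T\|\le1$ and $|\det T|=1/\det B$. Hence $\det B\ge1$ and $(\det B)^{-1}I\le|T|\le I$. Put $B'=B^{1/2}|T|B^{1/2}$. Then $B'\le B\le(\det B)B'$. Since $B^{1/2}JB^{1/2}=T^{-1}$,
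\[
B'JB'=B^{1/2}|T|\,T^{-1}|T|B^{1/2}=B^{1/2}TB^{1/2}=J.
\]
So $JB'J=(B')^{-1}$, and $X=\log B'$ anticommutes with $J$. This proves (1).

For (2), note that $\mu_k\le\lambda$ for $k\le2K$, while $\mu_k\ge\lambda$ for $2K<k\le2N$. By interlacing,
\[
\Theta[B](\lambda)\ge\sum_{k=1}^{2K}\log(\rho_k\mu_k)\ge\log\det B_K.
\]
The last quantity is nonnegative because $B_K$ is admissible.
\end{proof}

\subsection{Trace inequalities}
We use the Araki--Lieb--Thirring inequality \cite{Ar}. It states that positive matrices $U$ and $V$ satisfy $\tr(UVU)^p\le\tr(U^pV^pU^p)$ for $p\ge1$, and the reverse inequality for $0<p\le1$.

\begin{proof}[Proof of Lemma \ref{traces}]
We have $e^X\pm J=e^{X/2}(I\pm J)e^{X/2}\ge0$, so $e^X$ is admissible. The inverse of $M^{-1/2}e^XM^{-1/2}$ is $JM^{1/2}e^XM^{1/2}J$, so $\rho_k=1/\tau_k$ when the $\tau_k$ are listed in increasing order. Since $\tr X=0$, we have $\prod\tau_k=\prod\mu_k$. Formula \eqref{dual} now follows from $\log_+x=\log x+\log_+(1/x)$. In particular, $\Theta[e^X]$ has compact support in $(0,\infty)$.

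Let $p>0$. Integrating \eqref{dual}, we obtain
\begin{equation}\label{moment}
p^2\int_0^\infty\lambda^{p-1}\Theta[e^X](\lambda)\,d\lambda=\tr(M^{1/2}e^XM^{1/2})^p-\tr M^p.
\end{equation}
Odd powers of $X$ anticommute with $J$ and so have zero diagonal. Therefore $(e^{tX})_{nn}=(\cosh tX)_{nn}$, and
\begin{equation}\label{cosh}
\tfrac12t^2\|Xe_n\|^2\le(e^{tX})_{nn}-1\le\tfrac12t^2\cosh(t\|X\|)\,\|Xe_n\|^2.
\end{equation}
For $p\ge1$, Jensen's inequality and the Araki--Lieb--Thirring inequality give
\[
\sum_n|n|^p\big((e^X)_{nn}\big)^p\le\tr(M^{1/2}e^XM^{1/2})^p\le\sum_n|n|^p(e^{pX})_{nn}.
\]
For $0<p\le1$, both inequalities are reversed.

Put $\Sigma_p=\sum_n|n|^p\|Xe_n\|^2$. In either case, \eqref{cosh} and Bernoulli's inequality show that the quantity \eqref{moment} lies between
\[
\tfrac12\min(p,p^2)\,\Sigma_p\qquad\text{and}\qquad\tfrac12\max(p,p^2)\cosh\big(\max(1,p)\|X\|\big)\,\Sigma_p.
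\]
Dividing by $p^2$ proves \eqref{lower} and \eqref{upper} for $p>0$. Letting $p\to0$ in \eqref{lower} gives the case $p=0$.
\end{proof}

\begin{thebibliography}{DGMRV}

\bibitem[Ar]{Ar} H. Araki, \emph{On an inequality of Lieb and Thirring}, Lett. Math. Phys. 19 (1990), 167--170.

\bibitem[Bi]{Bi} C. J. Bishop, \emph{Function theoretic characterizations of Weil--Petersson curves}, Rev. Mat. Iberoam. 38 (2022), 2355--2384.

\bibitem[CGGS]{CGGS} B. Colbois, A. Girouard, C. Gordon and D. Sher, \emph{Some recent developments on the Steklov eigenvalue problem}, Rev. Mat. Complut. 37 (2024), 1--161.

\bibitem[DGMRV]{DGMRV} E. B. Dryden, C. Gordon, J. Moreno, J. Rowlett and C. Villegas-Blas, \emph{The Steklov spectrum of convex polygonal domains II: investigating spectral determination}, preprint. Part I is arXiv:2408.01529.

\bibitem[Du]{Du} P. L. Duren, \emph{Theory of $H^p$ spaces}, Academic Press, 1970.

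\bibitem[Ed1]{Ed1} J. Edward, \emph{An inverse spectral result for the Neumann operator on planar domains}, J. Funct. Anal. 111 (1993), 312--322.

\bibitem[Ed2]{Ed2} J. Edward, \emph{Pre-compactness of isospectral sets for the Neumann operator on planar domains}, Comm. Partial Differential Equations 18 (1993), 1249--1270.

\bibitem[EW]{EW} J. Edward and S. Wu, \emph{Determinant of the Neumann operator on smooth Jordan curves}, Proc. Amer. Math. Soc. 111 (1991), 357--363.

\bibitem[GPPS]{GPPS} A. Girouard, L. Parnovski, I. Polterovich and D. A. Sher, \emph{The Steklov spectrum of surfaces: asymptotics and invariants}, Math. Proc. Cambridge Philos. Soc. 157 (2014), 379--389.

\bibitem[GP]{GP} A. Girouard and I. Polterovich, \emph{Spectral geometry of the Steklov problem}, J. Spectr. Theory 7 (2017), 321--359.

\bibitem[HPS]{HPS} J. Hersch, L. E. Payne and M. M. Schiffer, \emph{Some inequalities for Stekloff eigenvalues}, Arch. Rational Mech. Anal. 57 (1975), 99--114.

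\bibitem[HST]{HST} T. Hu, J. Shi and Q. Tang, \emph{Strictly convex Steklov-isospectral plane domains}, arXiv:2608.10557.

\bibitem[JW]{JW} Y. Jin and Z. Wang, \emph{The Steklov determinant and compactness of isospectral planar domains}, arXiv:2608.22330.

\bibitem[JS1]{JS1} A. Jollivet and V. Sharafutdinov, \emph{An inequality for the Steklov spectral zeta function of a planar domain}, J. Spectr. Theory 8 (2018), 271--296.

\bibitem[JS2]{JS2} A. Jollivet and V. Sharafutdinov, \emph{Steklov zeta-invariants and a compactness theorem for isospectral families of planar domains}, J. Funct. Anal. 275 (2018), 1712--1755.

\bibitem[KLP]{KLP} M. Karpukhin, J. Lagac\'e and I. Polterovich, \emph{Weyl's law for the Steklov problem on surfaces with rough boundary}, Arch. Ration. Mech. Anal. 247 (2023), Paper No. 77.

\bibitem[KLPPS]{KLPPS} S. Krymski, M. Levitin, L. Parnovski, I. Polterovich and D. A. Sher, \emph{Inverse Steklov spectral problem for curvilinear polygons}, Int. Math. Res. Not. (2021), 1--37.

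\bibitem[Le]{Le} O. Lehto, \emph{Univalent functions and Teichm\"uller spaces}, Springer, 1987.

\bibitem[LPPS]{LPPS} M. Levitin, L. Parnovski, I. Polterovich and D. A. Sher, \emph{Sloshing, Steklov and corners: asymptotics of Steklov eigenvalues for curvilinear polygons}, Proc. Lond. Math. Soc. 125 (2022), 359--487.

\bibitem[MO]{MO} V. A. Marchenko and I. V. Ostrovskii, \emph{A characterization of the spectrum of Hill's operator}, Math. USSR-Sb. 26 (1975), 493--554.

\bibitem[NS]{NS} S. Nag and D. Sullivan, \emph{Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle}, Osaka J. Math. 32 (1995), 1--34.

\bibitem[PST]{PST} I. Polterovich, D. A. Sher and J. A. Toth, \emph{Nodal length of Steklov eigenfunctions on real-analytic Riemannian surfaces}, J. Reine Angew. Math. 754 (2019), 17--47; arXiv:1506.07600.

\bibitem[Po1]{Po1} Ch. Pommerenke, \emph{Univalent functions}, Vandenhoeck \& Ruprecht, 1975.

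\bibitem[Po2]{Po2} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem[Sh]{Sh} Y. Shen, \emph{On Grunsky operator}, Sci. China Ser. A 50 (2007), 1805--1817.

\bibitem[TT]{TT} L. A. Takhtajan and L.-P. Teo, \emph{Weil--Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. 183 (2006), no. 861.

\bibitem[Tr]{Tr} E. Trubowitz, \emph{The inverse problem for periodic potentials}, Comm. Pure Appl. Math. 30 (1977), 321--337.

\end{thebibliography}

\end{document}
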